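\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[Bifurcation structure without symmetry]{The Joseph--Lundgren bifurcation structure in domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The solutions of the Gelfand problem $-\Delta u=\lambda e^u$ in a ball of dimension $N\ge3$ form one curve, which is parametrized by $\max u$ and ends at a singular solution. The curve oscillates infinitely often if $N\le 9$ and is monotone if $N\ge10$. This theorem and its extensions to other nonlinearities rest on radial symmetry.

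We prove that the same description of the entire solution set holds, for every $N\ge3$, in all domains that are Lipschitz close to a ball. We also prove that it holds in every smooth bounded convex domain, once $e^u$ is replaced by a suitable convex function that agrees with it for large $u$. In both settings there are infinitely many solutions for one value of $\lambda$ if $N\le9$, and at most one solution for each $\lambda$ if $N\ge10$.
\end{abstract}

\maketitle

\section{Introduction}
Let $N\ge3$ and let $\Omega\subset\R^N$ be a bounded Lipschitz domain. This paper concerns the set of all solutions $(\lambda,u)$, with $\lambda>0$ and $u\in C^2(\Omega)\cap C(\overline\Omega)$, of
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
Our nonlinearities satisfy
\begin{equation}\label{asf}
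\begin{gathered}
f\in C^\infty[0,\infty)\text{ is positive, nondecreasing and convex,}\\
f(u)=e^u\text{ for large }u.
\end{gathered}\tag{$f$}
\end{equation}

In a ball, all solutions are radial by the theorem of Gidas, Ni and Nirenberg \cite{GNN}. For $f=e^u$, Joseph and Lundgren \cite{JL} determined the radial solutions, and their result gives the following two properties.
\begin{itemize}
\item[(S1)] For each $\alpha>0$ there is exactly one solution $(\lambda(\alpha),u_\alpha)$ with $\max u_\alpha=\alpha$, and it depends continuously on $\alpha$.
\item[(S2)] There are $\lambda_*>0$ and $x_*\in\Omega$ such that, as $\alpha\to\infty$, $\lambda(\alpha)\to\lambda_*$ and $u_\alpha\to u_*$ locally uniformly in $\overline\Omega\setminus\{x_*\}$. The limit $u_*\in H^1_0(\Omega)$ is a singular solution, and for some $\sigma>0$
\begin{equation}\label{sing}
u_*(x)=\log\frac{2(N-2)}{\lambda_*|x-x_*|^2}+O(|x-x_*|^\sigma)\qquad\text{as }x\to x_*.
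\end{equation}
\end{itemize}
Suppose that (S1) and (S2) hold. We say that the bifurcation diagram is of \emph{Type I} if $\lambda(\alpha)-\lambda_*$ takes both signs on every half-line $(\alpha_0,\infty)$, and of \emph{Type II} if $\lambda(\alpha)$ is strictly increasing. In a ball with $f=e^u$, the diagram is of Type I for $3\le N\le9$ and of Type II for $N\ge10$ \cite{JL}.

This theorem has grown into a classification for general supercritical nonlinearities in a ball, through the work of Miyamoto \cite{Mi14,Mi18} and of Miyamoto and Naito \cite{MN}. Kumagai \cite{Ku} treated the borderline growth. He showed for instance that, when $N=10$, the curve for $e^u(1+u)^\gamma$ turns infinitely often if $\gamma>1/12$ and finitely often if $\gamma<1/12$; see also \cite{KM}. In all these works the problem is an ordinary differential equation, and (S1) follows from uniqueness for the initial value problem.

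One is led to ask whether the structure being classified survives when the symmetry is removed. Our first result shows that it does. We call a domain \emph{$\e$-round}, with center $\xi$ and radius $\max e^{\varphi}$, if it has the form
\[
\{\xi+r\theta:\ \theta\in\Sp,\ 0\le r<e^{\varphi(\theta)}\},\qquad
|\varphi(\theta)-\varphi(\theta')|\le\e|\theta-\theta'|.
\]
Examples are the small $C^1$ perturbations of a ball and the convex domains that are Hausdorff close to a ball.

\begin{theorem}\label{thmA}
For every $N\ge3$ there is $\e>0$ with the following property. If $\Omega$ is $\e$-round and $f=e^u$, then {\rm(S1)} and {\rm(S2)} hold, and the bifurcation diagram of \eqref{gelfand} is of
\begin{itemize}
\item[(i)] Type I if $3\le N\le 9$;
\item[(ii)] Type II if $N\ge10$.
\end{itemize}
\end{theorem}

Earlier results without symmetry describe parts of the diagram. Let $\lambda^*$ be the supremum of the parameters for which \eqref{gelfand} is solvable. The limit of the minimal solutions as $\lambda\uparrow\lambda^*$ is called the extremal solution. In smooth domains it is bounded for $N\le9$ \cite{CFRS}. In these dimensions, Dancer \cite{Da00}, Dancer and Farina \cite{DF}, and Figalli and Zhang \cite{FZ} showed, for various classes of domains and nonlinearities, that an unbounded branch contains infinitely many degenerate solutions. This does not exclude other branches, and it does not show that $\lambda$ converges or takes some value infinitely often. For small $C^2$ deformations of a ball, D\'avila and Dupaigne \cite{DD} constructed a singular solution when $N\ge4$, and proved that it is the extremal solution when $N\ge11$. Theorem \ref{thmA} includes the dimensions $3$ and $10$, and it determines all classical solutions.

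Theorem \ref{thmA} does not extend to all convex domains. For $f=e^u$ the extremal solution in a thin ellipsoid is bounded in every dimension \cite{Da93}, which rules out Type II. Brezis and V\'azquez \cite{BV} (see also \cite[Open Problem 6.1]{Br}) asked whether, for $N\ge10$, some other nonlinearity has an unbounded extremal solution in a given convex domain. After work of Yu and Zhou \cite{YZ} on thin ellipsoids, Peng, Tao and Zou \cite{PTZ} recently answered this question affirmatively by constructing a stable singular solution. Our main result shows that every smooth convex domain carries the whole Joseph--Lundgren diagram, in every dimension $N\ge 3$.

\begin{theorem}\label{thmB}
Let $N\ge3$ and let $\Omega\subset\R^N$ be a smooth bounded convex domain. There is a function $f$ satisfying \eqref{asf} for which {\rm(S1)} and {\rm(S2)} hold and the bifurcation diagram of \eqref{gelfand} is of
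\begin{itemize}
\item[(i)] Type I if $3\le N\le 9$;
\item[(ii)] Type II if $N\ge10$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ and $f$ be as in Theorem \ref{thmA} or Theorem \ref{thmB}.
\begin{itemize}
\item[(i)] If $3\le N\le9$, then \eqref{gelfand} has infinitely many solutions for $\lambda=\lambda_*$.
\item[(ii)] If $N\ge10$, then \eqref{gelfand} has exactly one solution for $0<\lambda<\lambda_*$ and none for $\lambda\ge\lambda_*$. The extremal solution is $u_*$.
\end{itemize}
\end{corollary}

\begin{remark}
Only classical solutions are classified here. We make no claim about singular solutions other than $u_*$. We also do not treat power nonlinearities or the borderline nonlinearities of \cite{Ku}.
\end{remark}

Both theorems depend on an a priori estimate that takes the place of \cite{GNN}. It requires no assumption on the stability, the Morse index or the energy of the solution. Let $E_\alpha$ be the radial solution of $-\Delta E=e^E$ in $\R^N$ with $E_\alpha(0)=\alpha$.

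\begin{theorem}\label{thmC}
Let $N\ge3$. There is $\sigma>0$ such that for every $\eta>0$ the following holds with some $\e>0$. Let $D$ be $\e$-round, let $-\Delta u=e^u$ in $D$ and $u=0$ on $\partial D$, and suppose that $\alpha:=\max u\ge1/\e$. Then $u$ has a unique maximum point $x_0$, this point is nondegenerate, $\overline{B_1(x_0)}\subset D$, and
\[
|u(x)-E_\alpha(x-x_0)|\le\eta\,\bigl(|x-x_0|+e^{-\alpha/2}\bigr)^\sigma\qquad\text{in }B_1(x_0).
\]
\end{theorem}

To prove it, we observe that a superlevel set of a solution carries a Dirichlet problem of the same kind. If one superlevel set is nearly round, moving planes bounds the asymmetry of all higher ones. A linearization then shows that a higher one is rounder, and this can be iterated. A related use of reflections, for geometric flows, is due to Chow and Gulliver \cite{CG}. Our weighted linear estimate is of the kind used in \cite{MP,DD}.

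In a general convex domain we first need one round level set. We use the method of \cite[Section 2]{PTZ}, in which small convex changes of the nonlinearity make the Hessian of a stable solution at its maximum nearly scalar. It then has to be shown that \emph{every} solution follows the stable ones up to the level where the exponential takes over. For this we apply a weighted Pohozaev identity to the difference of two solutions, a device known from uniqueness results for small $\lambda$ \cite{Sc}. We combine it with an $\e$-regularity lemma for exponential growth.

Section 2 collects the tools, and Section 3 proves Theorem \ref{thmC}. Section 4 constructs the nonlinearity for a convex domain and gives the a priori estimates there. Theorems \ref{thmA} and \ref{thmB} are proved together in Section 5. The appendix contains the proof of the $\e$-regularity lemma.

\section{Preliminaries}
We put
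\[
m=\frac{N-2}{2},\qquad s_\alpha=e^{-\alpha/2},\qquad r=|x|,
\]
and write $\bar u(r)$ for the mean of $u$ over $\partial B_r$. In compactness arguments we pass to subsequences without comment. A solution is \emph{strictly stable} if the first Dirichlet eigenvalue of $-\Delta-\lambda f'(u)$ is positive. We often use Hardy's inequality $\int|\nabla\phi|^2\ge m^2\int\phi^2/r^2$, in which $m^2\ge1/4$.

If $u\in C^2$ and $-\Delta u\ge\lambda e^u$ in a ball centered at $0$, Jensen's inequality gives $-\Delta\bar u\ge\lambda e^{\bar u}$. Hence $-\bar u'\ge\lambda re^{\bar u}/N$, and
\begin{equation}\label{mean}
e^{-\bar u(r)}\ge e^{-u(0)}+\frac{\lambda r^2}{2N}.
\end{equation}

\subsection{Radial solutions}
We call $f\in C^\infty(\R)$ \emph{admissible} if it is nondecreasing and convex, $f(t)\ge e^t$ for all $t$, and $f(t)=e^t$ for $t\ge1$. Fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-1/2$ and $\chi(t)=t$ for $t\ge1/2$. Then $0\le\chi'\le1$, and
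\[
h(t):=1+\chi(e^t-1)
\]
is admissible, equals $1$ for $t\le-1$, and satisfies $h'\le e^t$.

From now on $f_\infty$ is either $e^t$ or $h$. For $\alpha\in\R$, let $U_\alpha$ be the radial solution of $-\Delta U=f_\infty(U)$ in $\R^N$ with $U_\alpha(0)=\alpha$. Let $U_\infty$ be the radial solution in $\R^N\setminus\{0\}$ that agrees near $0$ with $E_\infty:=\log(2(N-2)/r^2)$. A \emph{Jacobi field} of a solution is a solution of the linearized equation.

\begin{lemma}\label{radial}
\begin{itemize}
\item[(i)] We have $U_\alpha'<0$ for $r>0$, and $U_\alpha\to U_\infty$ in $C^2_{\rm loc}(0,\infty)$ as $\alpha\to\infty$. For large $\alpha$, $U_\alpha=E_\alpha$ on $(0,1/2]$. Every nonincreasing radial solution in a punctured ball equals $U_\alpha$ for some $\alpha\in(-\infty,\infty]$.
\item[(ii)] If $N\ge10$, then $f_\infty'(U_\alpha)\le m^2/r^2$ for all $\alpha\le\infty$.
\item[(iii)] Let $N\le9$ and $\Phi_\alpha:=\partial_\alpha U_\alpha$. As $\alpha\to\infty$, $s_\alpha^{-m}\Phi_\alpha$ is bounded in $C^2_{\rm loc}(0,\infty)$, and $|\Phi_\alpha|\le Cs_\alpha^m(r+s_\alpha)^{-m}$ for $r\le1/2$. If $Z\not\equiv0$ is a radial Jacobi field of $U_\infty$, then $s_\alpha^{-m}(U_\infty-U_\alpha)$ converges locally uniformly in $(0,\infty)$ to a positive multiple of $Z$ as $\alpha\to\infty$ along a suitable arithmetic progression.
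\end{itemize}
\end{lemma}

\begin{proof}
We have $E_\alpha(r)-E_\infty(r)=w(r/s_\alpha)$, where $w=E_0-E_\infty$. As a function of $\log r$, $w$ solves
\[
\ddot w+(N-2)\dot w+2(N-2)(e^w-1)=0,
\]
and $(w,\dot w)\to0$ as $r\to\infty$ \cite{JL}. The only radial solution of $-\Delta E=e^E$ that tends to $\infty$ at the origin is $E_\infty$ \cite[Theorem 1.1]{MN}, and bounded singularities are removable. Since $E_\infty(1/2)>2$, this gives (i).

For $N\le9$ the equilibrium $w=0$ is a focus. Thus $w=ar^{-m}\cos(\omega\log r+\theta_0)+o(r^{-m})$ with $a\ne0$ and $\omega^2=2(N-2)-m^2>0$, and this expansion may be differentiated. The radial Jacobi fields of $E_\infty$ are the multiples of $r^{-m}\cos(\omega\log r+\theta)$, $\theta\in\R$. So (iii) holds on $(0,1/2]$, and the differential equation extends it to $(0,\infty)$.

For (ii) it is enough to show $U_\alpha<E_\infty$ for finite $\alpha$, because $2(N-2)\le m^2$. If $z=E_\infty-U_\alpha$ had a first zero $\rho$, then $z\in H^1_0(B_\rho)$ and $-\Delta z\le e^{E_\infty}(1-e^{-z})<m^2z/r^2$ in $B_\rho$. Testing with $z$ contradicts Hardy's inequality.
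\end{proof}

By \eqref{mean} we have $r^2e^{E_0}<2N$, and this quantity tends to $2(N-2)$ at infinity. We can therefore fix $\sigma\in(0,1/4)$ such that
\begin{equation}\label{sigma}
2\sigma(2\sigma+N-2)+\sup_{r>0} r^2e^{E_0(r)}<2N.
\end{equation}
Consider the Jacobi equation of $E_\infty$,
\begin{equation}\label{euler}
\Delta z+2(N-2)r^{-2}z=0.
\end{equation}
The component of $z$ along a spherical harmonic of degree $l$ solves an Euler equation, whose exponents are as follows.
\begin{itemize}
\item For $l=0$ they have real part $-m$ if $N\le9$, and they are negative if $N\ge10$.
\item For $l=1$ they are $-1$ and $3-N$.
\item For $l\ge2$ they are $\gamma_l$ and $2-N-\gamma_l$, where $\gamma_l>2\sigma$ by \eqref{sigma}.
\end{itemize}

\subsection{Moving planes and $\e$-regularity}
We write $|x\wedge p|^2=|x|^2|p|^2-(x\cdot p)^2$.

\begin{lemma}\label{planes}
Let $D$ be $\e$-round with center $0$ and radius $R$, where $0<\e\le1/100$. Let $u\in C^2(D)\cap C(\overline D)$ be constant on $\partial D$ and solve $-\Delta u=f(u)$, where $0<f\in C^1$. Then, for $x\in D$,
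\begin{itemize}
\item[(i)] $u(x)<u(y)$ whenever $|y|\le|x|-6\e R$;
\item[(ii)] $\partial_eu(x)<0$ whenever $|e|=1$ and $x\cdot e\ge3\e R$. In particular, all critical points lie in $B_{3\e R}$, and $|x\wedge\nabla u|\le3\e R|\nabla u|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in\overline D$ and $x\cdot e>t\ge3\e R$, and let $y$ be the reflection of $x$ in the plane $\{x\cdot e=t\}$. Then $|x|^2-|y|^2=2t|x-y|$. We claim that $y\in D$. This is clear if $|y|<R/2$. Otherwise
\[
\log\frac{|x|}{|y|}\ge\frac{|x|^2-|y|^2}{2R^2}\ge\frac{3\e|x-y|}{R}>\e\Bigl|\frac x{|x|}-\frac y{|y|}\Bigr|,
\]
which proves the claim. So the planes can be moved down to $t=3\e R$. The method of Berestycki and Nirenberg \cite{BN}, which needs no regularity of the boundary, gives $u(x)<u(y)$, and $\partial_eu<0$ on each of these planes.

For (i), note that the plane bisecting $x$ and $y$ has distance at least $(|x|-|y|)/2$ from $0$. For the last inequality in (ii), take $e$ orthogonal to $\nabla u(x)$.
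\end{proof}

The next lemma is proved in the appendix. For related results see Pacard \cite{Pa} for powers and Da Lio \cite{DL} for $e^u$ with $N=3$.

\begin{lemma}\label{epsreg}
For every $\Lambda\ge1$ there are $\e_1>0$ and $C>0$ with the following property. Let $H\in C^1(B_1\times[0,\infty))$ and $\cH(x,t)=\int_0^tH(x,s)\,ds$ satisfy
\begin{equation}\label{structure}
0\le H\le\Lambda e^t,\qquad \cH\le\Lambda(1+t+H),\qquad|\nabla_x\cH|\le\Lambda(1+t)(1+H).
\end{equation}
If $0\le v\in C^2(B_1)$ solves $-\Delta v=H(x,v)$ and $\|v\|_{H^1(B_1)}\le\e_1$, then $v\le C$ in $B_{1/4}$.
\end{lemma}

\subsection{A weighted estimate}
Given $\alpha$ and a ball $B_{r_0}$, we put
\[
\|z\|_\gamma=\sup_{B_{r_0}}\,(r+s_\alpha)^{-\gamma}|z|.
\]

\begin{lemma}\label{weighted}
Fix $r_0>0$. Let $\gamma=\sigma$, or let $N\le9$ and $\gamma=\sigma-m$. There are $\eta>0$ and $C>0$ such that the following holds if $\alpha\ge1/\eta$ and $|W-e^{E_\alpha}|\le\eta e^{E_\alpha}$ in $B_{r_0}$. Let $z\in C^2(\overline{B_{r_0}})$ satisfy $z(0)=0$, and also $\nabla z(0)=0$ in case $\gamma>-1$. Then
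\[
\|z\|_\gamma\le C\Bigl(\|\Delta z+Wz\|_{\gamma-2}+\sup_{r_0/2\le r\le r_0}|z|\Bigr).
\]
\end{lemma}

\begin{proof}
Otherwise there are $\eta_j\to0$, $\alpha_j$, $W_j$ and $z_j$ such that $\|z_j\|_\gamma=1$ while the bracket tends to $0$. Let the norm be attained at $y_j$. Then $|y_j|<r_0/2$ for large $j$. Put $t_j=|y_j|+s_{\alpha_j}$. The functions $t_j^{-\gamma}z_j(t_j\,\cdot)$ converge in $C^1_{\rm loc}$, away from $0$ if $s_{\alpha_j}/t_j\to0$, to some $z\not\equiv0$.

Suppose that $s_{\alpha_j}/t_j\to0$. Then $z$ solves \eqref{euler} and $|z|\le r^\gamma$. Either $z$ is defined in a punctured ball and vanishes near its boundary, or it is defined in $\R^N\setminus\{0\}$. Since $\gamma$ is not the real part of an exponent, all components of $z$ vanish in both cases. This is a contradiction.

In the remaining case, $z$ is a Jacobi field of $E_\beta$ in $\R^N$ for some finite $\beta$, and $|z|\le C(1+r)^\gamma$. Its radial part vanishes because $z(0)=0$. Its part of degree one is $\xi\cdot\nabla E_\beta$ for some $\xi\in\R^N$. If $\gamma>-1$, then $\xi=0$ because $\nabla z(0)=0$. If $\gamma<-1$, then $\xi=0$ because $rE_\beta'\to-2$. Finally, let $a(r)$ be a component of degree $l\ge2$. By \eqref{sigma}, $r^{2\sigma}$ is a strict supersolution of its equation. So $a/r^{2\sigma}$ has no positive maximum and no negative minimum. It tends to $0$ at $0$ and at $\infty$, and hence $a=0$. Again we have a contradiction.
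\end{proof}

\section{Asymptotic behavior of large solutions}
We say that $u_j\to U_\alpha$ \emph{in $B_R$} if the convergence holds in $C^2_{\rm loc}(B_R)$ when $\alpha<\infty$, and in $C^2_{\rm loc}(B_R\setminus\{0\})$ when $\alpha=\infty$.

\begin{lemma}\label{compact}
Let $f_j$ be admissible, $f_j\to f_\infty$ in $C^1_{\rm loc}(\R)$, and $\lambda_j\to1$. Let $u_j$ be uniformly bounded below and solve $-\Delta u_j=\lambda_jf_j(u_j)$ in $B_R$. Suppose that $\sup u_j\to\alpha\in(-\infty,\infty]$ and that
\begin{equation}\label{almost}
u_j(x)\le u_j(y)\quad\text{whenever }|y|\le|x|-\eta_j,
\end{equation}
where $\eta_j\to0$. Then $u_j\to U_\alpha$ in $B_R$.
\end{lemma}

\begin{proof}
For $|x|\ge2\eta_j$ we have $u_j(x)\le\bar u_j(|x|/2)$. So \eqref{mean} gives
\begin{equation}\label{upper}
\lambda_je^{u_j(x)}\le8N/|x|^2\qquad\text{for }|x|\ge2\eta_j.
\end{equation}
Hence $u_j$ converges in $C^2_{\rm loc}(B_R\setminus\{0\})$. By \eqref{almost} the limit is radial and nonincreasing, so it equals some $U_\beta$. If $\beta=\infty$, then $\alpha=\infty$ and we are done.

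Let $\beta<\infty$. It suffices to bound $u_j$ near $0$, for then the convergence holds in $C^2_{\rm loc}(B_R)$ and $\beta=\alpha$. Let $c$ be a lower bound for all $u_j$ and put $F_j(t)=\int_c^tf_j$. Then $0\le F_j\le Cf_j$ on $[c,\infty)$. The Pohozaev identity and the divergence theorem give
\[
m\int_{B_\rho}|\nabla u_j|^2\le N\lambda_j\int_{B_\rho}F_j(u_j)+\frac\rho2\int_{\partial B_\rho}|\nabla u_j|^2
\le C\int_{\partial B_\rho}\bigl(|\nabla u_j|+\rho|\nabla u_j|^2\bigr).
\]
As $j\to\infty$, the right-hand side tends to a limit that is at most $C\rho^N$. Thus $v_j=u_j(\rho\,\cdot)-\min_{\partial B_\rho}u_j\ge0$ satisfies $\limsup\|v_j\|_{H^1(B_1)}\le C\rho$. Its equation satisfies \eqref{structure} for large $j$, with $\Lambda$ independent of small $\rho$. For small $\rho$, Lemma \ref{epsreg} gives the required bound.
\end{proof}

\begin{lemma}\label{roundcompact}
Let $D_j$ be $\e_j$-round with center $0$ and radius $R_j$, where $\e_j\to0$. Let $-\Delta u_j=e^{u_j}$ in $D_j$, $u_j=0$ on $\partial D_j$, and $\max u_j\to\alpha\in(0,\infty]$. Then $R_j$ tends to the zero $R_\alpha$ of $E_\alpha$, the maximum points of $u_j$ tend to $0$, and $u_j\to E_\alpha$ in $B_{R_\alpha}$.
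\end{lemma}

\begin{proof}
The radii are bounded by \eqref{mean}. By Lemma \ref{planes}(ii), the set $\{u_j>t\}$ is smooth and star-shaped for small $t>0$. We apply the Pohozaev identity there and let $t\to0$. This gives $m\int u_je^{u_j}\le N\int e^{u_j}$, and therefore
\[
\int_{D_j}|\nabla u_j|^2=\int_{D_j}u_je^{u_j}\le CR_j^N.
\]
Suppose that $R_j\to0$. Lemma \ref{epsreg}, applied to $u_j(R_jx/2)$, then bounds $u_j$ in $B_{R_j/8}$, where the maximum is attained. The equation now gives $u_j\le CR_j^2$, which contradicts $\alpha>0$.

Hence $R_j\to R>0$, and Lemmas \ref{planes} and \ref{compact} show that $u_j\to E_\alpha$ in $B_R$. By \eqref{upper} and comparison, $0\le u_j\le C(R_j^2-r^2)$ in $D_j\setminus B_{R_j/2}$. So $E_\alpha(R)=0$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{improve}
There are $T>0$ and $0<\e_0<1/(T+1)$, depending only on $N$, with the following property. Let $D$ be $\e$-round with $0<\e\le\e_0$, let $-\Delta u=e^u$ in $D$ and $u=0$ on $\partial D$, and let $\max u\ge1/\e_0$. Then $\{u>T\}$ is $\e/2$-round.
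\end{lemma}

\begin{proof}
We fix $T$ below. If no $\e_0$ works, there are counterexamples $u_j$ in domains with center $0$, with $\e_j\to0$ and $\max u_j\to\infty$. By Lemma \ref{roundcompact}, $u_j\to E_\infty$ in $B_R$, where $R=\sqrt{2(N-2)}$.

Put $w_j=(u_j-\bar u_j)/\e_j$. By Lemma \ref{planes}(ii),
\[
\max_{\partial B_r}|w_j|\le3\pi R_j\max_{\partial B_r}|\nabla u_j|\to6\pi R/r.
\]
Moreover, $-\Delta w_j=e^{\bar u_j}(w_j+O(\e_j))$ on compact subsets of $B_R\setminus\{0\}$. So $w_j\to w$ in $C^1_{\rm loc}(B_R\setminus\{0\})$, where $w$ solves \eqref{euler}, $\bar w=0$ and $|w|\le6\pi R/r$.

Write $w=p(r)\cdot x/r+w^\perp$, where $p(r)\in\R^N$ and $w^\perp$ contains the degrees $l\ge2$. The bound on $w$ excludes the exponents $2-N-\gamma_l<-1$. Parseval's identity and interior estimates therefore give
\[
|w^\perp|+r|\nabla w^\perp|\le C(N)r^{2\sigma}\qquad\text{for }r\le R/2.
\]

Let $\rho=Re^{-T/2}$, so that $E_\infty(\rho)=T$, and put $\xi_j=\e_j\rho\,p(\rho)/2$. The level set $\{u_j=T\}$ converges to $\partial B_\rho$. On this level set $(x-\xi_j)\cdot\nabla u_j\to-2$, and
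\[
\frac{(x-\xi_j)\wedge\nabla u_j}{\e_j}
=x\wedge\nabla w-\frac{x\wedge p(\rho)}{\rho}+o(1)=x\wedge\nabla w^\perp+o(1).
\]
By the minimum principle and Lemma \ref{planes}, $\{u_j>T\}$ is the interior of a radial graph $e^{\varphi_j}$ about $\xi_j$. This graph satisfies
\[
|\nabla_{\Sp}\varphi_j|=\frac{|(x-\xi_j)\wedge\nabla u_j|}{|(x-\xi_j)\cdot\nabla u_j|}\le\e_j\bigl(C(N)\rho^{2\sigma}+o(1)\bigr).
\]
If $T=T(N)$ is large, then $\{u_j>T\}$ is $\e_j/2$-round for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Consider solutions $u_j$ in $\e_j$-round domains, with $\e_j\to0$ and $\alpha_j=\max u_j\to\infty$. Translate so that a maximum point is at $0$. By Lemma \ref{roundcompact}, $u_j\to E_\infty$ in $B_R$ with $R\ge\sqrt2$. In particular $u_j\ge1/2$ in $\overline{B_1}$ for large $j$.

The equation is invariant under $u\mapsto u(e^{-t/2}\,\cdot)-t$, so Lemma \ref{improve} can be iterated. It shows that $\{u_j>kT\}$ is $\e_j$-round for $0\le k\le k_j$, where $k_j$ is the first integer with $\alpha_j-k_jT<1/\e_0$.

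We first show that $u_j-E_{\alpha_j}\to0$ uniformly in $B_1$. Take $y_j\in B_1$, and let $t_j$ be the largest of the levels $kT$, $k\le k_j$, that does not exceed $u_j(y_j)-1/2$. Put
\[
\tilde u_j=u_j(e^{-t_j/2}\,\cdot)-t_j,\qquad\tilde y_j=e^{t_j/2}y_j,\qquad\beta_j=\alpha_j-t_j.
\]
Then $1/2\le\tilde u_j(\tilde y_j)\le1/\e_0$, and $\beta_j\to\beta\in[1/2,\infty]$. Apply Lemma \ref{roundcompact} in $\{\tilde u_j>0\}$. It shows that the centers of these sets tend to $0$ and that $\tilde u_j\to E_\beta$ in $B_{R_\beta}$. By Lemma \ref{planes}(i), the points $\tilde y_j$ stay in a compact subset of $B_{R_\beta}$, and they stay away from $0$ if $\beta=\infty$. Hence
\[
u_j(y_j)-E_{\alpha_j}(y_j)=\tilde u_j(\tilde y_j)-E_{\beta_j}(\tilde y_j)\to0,
\]
as claimed.

Now $z_j=u_j-E_{\alpha_j}$ vanishes at $0$ together with its gradient. It solves $\Delta z_j+W_jz_j=0$ with $W_j=(1+o(1))e^{E_{\alpha_j}}$. Lemma \ref{weighted} gives $\|z_j\|_\sigma\to0$ in $B_1$. Finally, all maximum points of $u_j$ lie within $o(s_{\alpha_j})$ of $0$, and $u_j(s_{\alpha_j}\cdot)-\alpha_j\to E_0$ in $C^2_{\rm loc}(\R^N)$. Since $D^2E_0(0)=-I/N$, the maximum point is unique and nondegenerate.
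\end{proof}

\section{Reduction results for convex domains}
In this section $\Omega$ is smooth, bounded and convex. A \emph{copy} of $\Omega$ is its image under a translation and a dilation.

\subsection{Stable solutions with a round top}
Let $T_\Omega$ solve $-\Delta T_\Omega=1$ in $\Omega$, $T_\Omega=0$ on $\partial\Omega$. The function $\sqrt{T_\Omega}$ is concave \cite{Ke}, and its Hessian is negative definite by the constant rank theorem \cite{KL}. So $T_\Omega$ has a unique, nondegenerate maximum point, which we take as the origin. By concavity and Hopf's lemma, $x\cdot\nabla T_\Omega<0$ in $\overline\Omega\setminus\{0\}$.

For a positive definite matrix $A$, let $\kappa(A)$ be the ratio of its largest and smallest eigenvalues. Fix $\kappa_0\ge\max\{2,\kappa(-D^2T_\Omega(0))\}$ and then
\[
K>\max\Bigl\{8N\kappa_0,\ \sup_{\Omega\setminus\{0\}}\frac{|x|^2}{T_\Omega(0)-T_\Omega(x)}\Bigr\}.
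\]
In this section $C$ and $c$ denote positive constants that depend only on $N$, $\kappa_0$ and $K$, and $\tau>0$ is small in terms of these numbers.

A \emph{$\tau$-background} consists of a copy $\Omega'$ of $\Omega$, a number $b<0$, and a function $g\in C^\infty(\R)$. We require $g$ to be positive, nondecreasing, convex, constant near $-\infty$ and affine near $+\infty$, with $g(0)=1$. We also require that the problem
\[
-\Delta w=\lambda g(w)\ \text{ in }\Omega',\qquad w=b\ \text{ on }\partial\Omega'
\]
has a minimal solution $w_\lambda$ for $0<\lambda\le1$, and that the following hold.
\begin{itemize}
\item[(B1)] $|t|g'(t)\le3\tau g(t)$ for $t\le0$.
\item[(B2)] $\max w_1=w_1(0)=0$, and $\sup_{x\neq0}|x|^2g(w_1)/|w_1|<K$.
\item[(B3)] Each $w_\lambda$ has a nondegenerate maximum point $x_\lambda$, and $(x-x_\lambda)\cdot\nabla w_\lambda<0$ in $\overline{\Omega'}\setminus\{x_\lambda\}$.
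\end{itemize}
Since $w_\lambda\le w_1$, we have for all $\lambda\le1$
\begin{equation}\label{small}
|x|^2g(w_\lambda)\le K|w_\lambda|,\qquad g'(w_\lambda)\le3\tau K/|x|^2.
\end{equation}
So $w_\lambda$ is strictly stable and depends smoothly on $\lambda$. We put $A=-D^2w_1(0)$, which has trace $1$. The choice $g\equiv1$, $b=-T_\Omega(0)$ is a $\tau$-background for every $\tau$.

For $\delta>0$, the \emph{zoomed} background is given by $\Omega'/\delta$, $b/\delta^2$ and $g^\delta(t)=g(\delta^2t)$. Its solutions are $w^\delta_\lambda=\delta^{-2}w_\lambda(\delta\,\cdot)$. Conditions (B1)--(B3) and the matrix $A$ are unchanged. As $\delta\to0$, we have $(\log g^\delta)'\to0$ uniformly on $\R$. By comparison, $w_\lambda-b\le\lambda(w_1-b)$, so $\max w_\lambda\le(1-\lambda)b$. Consequently, for every $L>0$, and uniformly among the $\lambda$ with $\max w_\lambda^\delta\ge-L$, we have $1-\lambda=O(\delta^2)$ and $x_\lambda=O(\delta^2)$, and
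\begin{equation}\label{zoom}
w^\delta_\lambda-\max w^\delta_\lambda\to-\tfrac12Ax\cdot x\quad\text{in }C^\infty_{\rm loc}(\R^N)\text{ as }\delta\to0.
\end{equation}

The construction in the next lemma, and the calculation in its Step 3, follow \cite[Section 2]{PTZ}. We give the proof because we need the additional properties (B1)--(B3).

\begin{lemma}\label{background}
For every small $\tau>0$ there is a $\tau$-background with $|A-I/N|\le C\tau$.
\end{lemma}

\begin{proof}
From a $\tau$-background with $\kappa(A)\le\kappa_0$ we construct another one, whose matrix $\tilde A$ satisfies
\begin{equation}\label{contract}
\kappa(\tilde A)-1\le(1-c\tau)(\kappa(A)-1)+C\tau^2.
\end{equation}
For small $\tau$ this preserves the bound $\kappa\le\kappa_0$. Starting from $g\equiv1$, finitely many steps then give $\kappa\le1+C\tau$.

Put $k(t)=2\chi(t+1/2)$. Then $k=0$ for $t\le-1$, $k(0)=1$ and $0\le k'\le2$. On $\Omega'/\delta$, with boundary value $b/\delta^2$, we use the nonlinearity
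\[
\tilde g=g^\delta+\tau k.
\]
Here $\delta$ is small, depending on $\tau$ and on the given background. For $t\le-1$, $\tilde g$ inherits (B1). For $-1\le t\le0$ we have $|t|\tilde g'\le2\tau+o(1)\le3\tau\tilde g$. So (B1) holds for $\tilde g$.

\emph{Step 1: the new solutions.} Let $w=w^\delta_\lambda$, $\lambda\le1$. By \eqref{small}, $\{w\ge-2\}\subset B_{\sqrt{3K}}$. Outside this ball, (B1) and \eqref{small} give $(g^\delta)'(w+1)\le12\tau K/r^2$. Hence $(g^\delta)'(w+1)\le\frac18(1+r^2)^{-1}$ everywhere. We also have $-\Delta(1+r^2)^{-1/4}\ge\frac14(1+r^2)^{-5/4}$. It follows that $w+C\tau(1+r^2)^{-1/4}$ is a supersolution of the new problem for a suitable $C$. So the minimal solution $\tilde w_\lambda=w+v$ exists, and
\begin{equation}\label{vbound}
0\le v\le C\tau(1+r^2)^{-1/4}\le1.
\end{equation}
It is strictly stable, because $\tilde g'(\tilde w_\lambda)\le(\frac18+6K\tau)r^{-2}$. Thus it is continuous in $\lambda$, and there is $\tilde\lambda\in(0,1]$ with $\max\tilde w_{\tilde\lambda}=0$.

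\emph{Step 2: conditions (B3) and (B2).} If $\max w\le-1$, then $v=0$ and (B3) is inherited. Otherwise \eqref{zoom} applies. In the equation
\[
-\Delta v=\lambda\bigl(g^\delta(w+v)-g^\delta(w)\bigr)+\lambda\tau k(w+v),
\]
the first term has the form $a(x,v)v$, where $a$ and each of its derivatives are $O(\delta^2)$. The second term is supported in $B_{\sqrt{3K}}$. By \eqref{zoom}, \eqref{vbound} and interior estimates, the derivatives of $v$ up to order three are at most $C\tau$ at points at distance at least $1$ from the boundary.

Choose $\rho>0$ with $B_{2\rho}\subset\Omega'$ and $-D^2w_1\ge\frac34A$ in $B_\rho$. Since $A\ge I/(N\kappa_0)$, we get
\begin{equation}\label{concave}
-D^2\tilde w_\lambda\ge A/2\qquad\text{in }B_{\rho/\delta}.
\end{equation}
So $\tilde w_\lambda$ has a nondegenerate critical point $\tilde x$ with $|\tilde x|\le C\tau$, and $(x-\tilde x)\cdot\nabla\tilde w_\lambda<0$ in $B_{\rho/\delta}\setminus\{\tilde x\}$. The function $\delta^2v(\cdot/\delta)$ vanishes on $\partial\Omega'$. Outside $B_{\rho/2}$, both it and its Laplacian are $O(\delta^2)$. Hence $\delta^2\tilde w_\lambda(\cdot/\delta)\to w_1$ in $C^1(\overline{\Omega'}\setminus B_\rho)$, and (B3) follows.

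Now let $\lambda=\tilde\lambda$ and consider the quotient $|x-\tilde x|^2\tilde g(\tilde w_\lambda)/|\tilde w_\lambda|$. In $B_{\rho/\delta}$ it is at most $8N\kappa_0<K$, by \eqref{concave}. Outside this ball $w_1^\delta\to-\infty$ uniformly, and the quotient is at most
\[
\frac{(|x|+1)^2g^\delta(w_1^\delta+1)}{|w_1^\delta|-1}=(1+o(1))\frac{|x|^2g^\delta(w_1^\delta)}{|w_1^\delta|}.
\]
So its supremum is less than $K$. We move $\tilde x$ to the origin, divide $\tilde g$ by $1+\tau$, and dilate the domain by $(\tilde\lambda(1+\tau))^{1/2}$. The result is a $\tau$-background, and $\tilde A$ is a multiple of $-D^2\tilde w_{\tilde\lambda}(\tilde x)$.

\emph{Step 3: the new Hessian.} For $\lambda=\tilde\lambda$ we have $|\max w|\le C\tau$. Let $\delta\to0$. By \eqref{zoom} and \eqref{vbound}, any limit of $v$ is the Newtonian potential of a function supported in $\overline{B_{\sqrt{3K}}}$, which equals $\tau k(-\frac12Ax\cdot x)+O(\tau^2)$ in $C^1$.

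We may assume that $A$ is diagonal, with entries $a_1\le\dots\le a_N$. Let $\mathcal N$ be the Newtonian potential of $k(-\frac12Ax\cdot x)$. The Fourier transform of this density is a function of $|A^{-1/2}\xi|$. The substitution $\xi=A^{1/2}\zeta$ in the inversion formula, together with $k(0)=1$, gives
\[
-D^2\mathcal N(0)=\operatorname{diag}(a_id_i),\qquad d_i=\frac1{|\Sp|}\int_{\Sp}\frac{\theta_i^2}{A\theta\cdot\theta}\,d\theta.
\]
Therefore $-D^2\tilde w_{\tilde\lambda}(\tilde x)=\operatorname{diag}(a_i(1+\tau d_i))+O(\tau^2)$ for small $\delta$. Let $\theta'$ be $\theta$ with the coordinates $i$ and $l$ exchanged. Symmetrizing, we find
\[
d_i-d_l=\frac{a_l-a_i}{2|\Sp|}\int_{\Sp}\frac{(\theta_i^2-\theta_l^2)^2}{(A\theta\cdot\theta)(A\theta'\cdot\theta')}\,d\theta.
\]
The last integral lies between $c$ and $C$ for $i\ne l$. So the numbers $a_i(1+\tau d_i)$ are ordered as the $a_i$ are, and $d_1-d_N\ge c(\kappa(A)-1)$. This gives \eqref{contract}.
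\end{proof}

\subsection{A priori estimates for all solutions}
We consider sequences of problems
\begin{equation}\label{Pj}
-\Delta u=\lambda f_j(u)\ \text{ in }\Omega_j,\qquad u=b_j\ \text{ on }\partial\Omega_j.\tag{$P_j$}
\end{equation}

\begin{proposition}\label{reduction}
There are copies $\Omega_j$ of $\Omega$ that exhaust $\R^N$, numbers $b_j\to-\infty$, admissible functions $f_j\to h$ in $C^1_{\rm loc}(\R)$, and $r_1\ge1$ with the following properties. Let $(\lambda_j,u_j)$ be any solutions of \eqref{Pj}, for $j$ in any subsequence.
\begin{itemize}
\item[(i)] For large $j$, $\lambda_jf_j'(u_j)\le1/(8r^2)$ in $\Omega_j\setminus B_{r_1}$.
\item[(ii)] If $\max u_j\to-\infty$, then $u_j$ is strictly stable for large $j$.
\item[(iii)] If $\max u_j\to\alpha\in(-\infty,\infty]$, then $\lambda_j\to1$ and $u_j\to U_\alpha$ in every ball $B_R$, where $f_\infty=h$. For each $t$, the sets $\{u_j>t\}$ are uniformly bounded.
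\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the problems.} Let $c_0=2+\log(2N)$ and $\tau_j=1/j$. Take the $\tau_j$-background of Lemma \ref{background}, zoom it by a small $\delta_j$, and add $c_0$ to the unknown. Denote the result by $\Omega_j$, $b_j$, $g_j$ and $w_{j,\lambda}$. Thus $g_j(c_0)=1$, and for $w=w_{j,\lambda}$, $\lambda\le1$,
\begin{equation}\label{shifted}
(c_0-t)g_j'(t)\le3\tau_jg_j(t)\quad(t\le c_0),\qquad|x|^2g_j(w)\le K(c_0-w).
\end{equation}
We choose $\delta_j$ so small that $B_j\subset\Omega_j$, $b_j\le-j$ and $g_j'\le g_j/j$. By \eqref{zoom} we can also arrange that
\begin{equation}\label{parab}
\lambda_j\to1,\qquad w_{j,\lambda_j}-\max w_{j,\lambda_j}\to-\frac{r^2}{2N}\quad\text{in }C^2_{\rm loc}(\R^N)
\end{equation}
whenever $\max w_{j,\lambda_j}$ is bounded below. Since $g_j\to1$ locally uniformly, \eqref{shifted} shows that for each $L\ge1$
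\begin{equation}\label{levels}
\{w_{j,\lambda}\ge-L\}\subset B_{C\sqrt L}\qquad\text{for all large $j$ and all $\lambda\le1$.}
\end{equation}

Define
\[
f_j=g_j+q_j,\qquad q_j(t)=g_j(t)\,\chi\bigl(e^t/g_j(t)-1\bigr).
\]
The function $(a,a')\mapsto a+a\chi(a'/a-1)$ is convex for $a,a'>0$, nondecreasing in each variable, and at least $\max\{a,a'\}$. So, for large $j$, $f_j$ is admissible, and $f_j\to h$ in $C^1_{\rm loc}$. Moreover, $q_j$ is nondecreasing, $q_j=0$ for $t\le-1$, and $q_j\ge e^t/3$ for $t\ge1$. In Steps 2--4 we take $j$ large and omit the index.

\emph{Step 2: the equation for the difference.} Let $(\lambda,u)$ be a solution. If $\lambda\ge1$, then $u\ge w_1$ by minimality, and $w_1\ge c_0-1$ on $\partial B_1$ by \eqref{parab}. This contradicts \eqref{mean}. So $\lambda<1$. With $w=w_\lambda$, the difference $v=u-w\ge0$ vanishes on the boundary and solves
\[
-\Delta v=H(x,v),\qquad H(x,t)=\lambda\bigl(f(w+t)-g(w)\bigr)\ge\lambda q(w+t).
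\]
Let $\cH=\int_0^tH$. Since $g$ is convex and $q$ is nondecreasing,
\begin{equation}\label{gradH}
\nabla_x\cH=J\,\nabla w,\qquad0\le J:=\lambda\bigl(f(w+t)-f(w)-tg'(w)\bigr)\le H.
\end{equation}
Integration of the first inequality in \eqref{shifted} gives $\int_w^{c_0}(g(s)-g(w))\,ds\le6\tau(c_0-w)g(w)$. By convexity, $t^{-2}\int_w^{w+t}(g(s)-g(w))\,ds$ is nondecreasing in $t$. We split the integral defining $\cH$ at the level $c_0$ and use the second inequality in \eqref{shifted}. This yields
\begin{equation}\label{boundH}
\cH(x,t)\le\min\{6\tau Kt^2/|x|^2,\ t\}+C\lambda q(w+t).
\end{equation}

\emph{Step 3: the energy of the difference.} Put $\rho=|x-x_\lambda|$ and $I=\int\rho^{1/2}|\nabla v|^2$. Positive powers of $\rho$ are subharmonic. Integration by parts therefore gives
\begin{equation}\label{parts}
\int|\nabla(\rho^{1/4}v)|^2\le I,\qquad\int\rho^{1/2}vH(x,v)\le I.
\end{equation}
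The Pohozaev identity for the vector field $X=\rho^{1/2}(x-x_\lambda)$ reads
\[
\int\Bigl(\frac{\operatorname{div}X}2|\nabla v|^2-DX\nabla v\cdot\nabla v\Bigr)+\frac12\int_{\partial\Omega_j}|\nabla v|^2X\cdot\nu
=\int\bigl(\cH\operatorname{div}X+X\cdot\nabla_x\cH\bigr).
\]
Here $\operatorname{div}X=(N+\frac12)\rho^{1/2}$, $DX\le\frac32\rho^{1/2}$ and $X\cdot\nu\ge0$. By (B3) and \eqref{gradH}, $X\cdot\nabla_x\cH\le0$. Hence $I\le C\int\rho^{1/2}\cH$. For any $L\ge1$,
\[
\lambda q(u)\le L^{-1}vH+e^{c_0+L}\mathbf 1_{\{w\ge-L-1\}}.
\]
We combine this with \eqref{boundH}, \eqref{parts} and Hardy's inequality for $\rho^{1/4}v$, and obtain
\[
I\le C(\tau+L^{-1})I+Ce^{L}\int_{\{w\ge-L-1\}}\rho^{1/2}.
\]
Fix $L$ so large that the first term can be absorbed. If $\max w<-L-1$, then $v=0$. This proves (ii). Otherwise \eqref{levels} gives $|x_\lambda|\le C$ and $I\le C$. By \eqref{parts} and Sobolev's inequality, we have in both cases
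\begin{equation}\label{H1}
\|v\|_{H^1(B_1(x)\cap\Omega_j)}\le C|x|^{-1/4}\qquad\text{for }|x|\ge C.
\end{equation}

\emph{Step 4: the exterior region.} We check \eqref{structure} at points at distance at least $1$ from $\partial\Omega_j$. First, $H\le f(c_0+t)=e^{c_0+t}$, and the bound on $\cH$ follows from \eqref{boundH}. Put $M=c_0-w\ge0$. Since $|\Delta w|\le1$, the gradient estimate for nonnegative functions gives $|\nabla w|\le C(1+M)$. If $t\ge M/2-c_0-1$, then \eqref{gradH} gives $|\nabla_x\cH|\le C(1+t)H$. Otherwise $q(w+t)=0$, and \eqref{shifted} gives $H\le tg'(w+t)\le Ct/(1+M)$, so that $|\nabla_x\cH|\le Ct$.

Thus \eqref{H1} and Lemma \ref{epsreg} provide $r_1$ such that
\begin{equation}\label{exterior}
w\le u\le w+C\qquad\text{if }|x|\ge r_1\text{ and }\operatorname{dist}(x,\partial\Omega_j)\ge2.
\end{equation}
By \eqref{levels} we may enlarge $r_1$ so that $u\le-1$ and $c_0-u\ge(c_0-w)/2$ at these points. There $f'(u)=g'(u)\le12\tau K/|x|^2$, by \eqref{shifted}.

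Near the boundary of a smooth convex domain, moving planes shows that all solutions increase strictly along the inner normals, up to a distance that depends only on the domain \cite{GNN,FLN}. Call this distance $2d_j$, taking it smaller than the width of a tubular neighborhood of $\partial\Omega_j$. By scaling, $d_j\to\infty$. The origin is the maximum point of $w_1$, so its distance to the boundary is at least $2d_j$. Let $\operatorname{dist}(x,\partial\Omega_j)<d_j$, and let $x'$ be the point on the same normal at distance $d_j$. Then $|x'|\ge d_j$, $|x|\le2|x'|$ and $u(x)\le u(x')$. Hence $f'(u(x))\le48\tau K/|x|^2$, and (i) follows. Together with \eqref{levels} and \eqref{exterior}, this argument also shows that the sets $\{u_j>t\}$ are uniformly bounded.

\emph{Step 5: a round level set.} Let $\max u_j\to\alpha>-\infty$. By Step 3, $\max w_{j,\lambda_j}$ is bounded below, so \eqref{parab} applies. By Step 4, $v_j=u_j-w_{j,\lambda_j}$ converges in $C^1_{\rm loc}(\{r>r_1\})$ to a harmonic function. By \eqref{H1}, this function and its gradient tend to $0$ at infinity.

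Let $\eta>0$, and take $t$ very negative and then $j$ large. The set $\{u_j>t\}$ contains $B_{r_1+1}$, since $u_j\ge w_{j,\lambda_j}$. Its boundary lies in an annulus where $r$ is comparable to $\sqrt{|t|}$ and $|\nabla u_j+x/N|\le\eta$. So this set is $\e$-round with center $0$ and some radius $R_t$, where $\e R_t\le C\eta$. By Lemma \ref{planes}, the maximum points of $u_j$ tend to $0$, and \eqref{almost} holds in every fixed ball with some $\eta_j\to0$. Lemma \ref{compact} completes the proof of (iii).
\end{proof}

\section{Bifurcation structure}
We treat the two theorems together. In this section \eqref{Pj} is a sequence of one of two kinds.
\begin{itemize}
\item[(a)] $f_j=f_\infty=e^t$ and $b_j=b=0$, and $\Omega_j$ is $1/j$-round with center $0$ and radius $R=\sqrt{2(N-2)}$.
\item[(b)] It is the sequence of Proposition \ref{reduction}. Here $f_\infty=h$, $b=-\infty$ and $R=\infty$.
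\end{itemize}
Let $(\lambda_j,u_j)$ be solutions of \eqref{Pj}, along any subsequence. Let $u_j$ attain its maximum $\alpha_j$ at $x_j$, and let $\alpha_j\to\alpha\in[b,\infty]$. We write $s_j=s_{\alpha_j}$ and $v_j(y)=u_j(x_j+y/\sqrt{\lambda_j})$, and we record four facts.

\smallskip\noindent(C1) \emph{If $\alpha=b$, then $u_j$ is strictly stable for large $j$.} In case (a), comparison gives $\lambda_j\le C\alpha_j\to0$. In case (b), this is Proposition \ref{reduction}(ii).

\smallskip\noindent(C2) \emph{If $\alpha>b$, then $x_j\to0$, $\lambda_j\to\bar\lambda>0$, and $u_j\to U:=U_\alpha(\sqrt{\bar\lambda}\,\cdot)$ in $B_R$. If $\alpha=\infty$, then $\bar\lambda=1$.} This follows from Lemma \ref{roundcompact} and Proposition \ref{reduction}(iii).

\smallskip\noindent(C3) \emph{If $\alpha=\infty$, then $\|v_j-E_{\alpha_j}\|_\sigma\to0$ in $B_{1/2}$, and $v_j\le C$ outside $B_{1/2}$.} Indeed, by (C2), the set $\{v_j>1\}$ is $o(1)$-round. There $-\Delta v_j=e^{v_j}$, and Theorem \ref{thmC} applies to $v_j(e^{-1/2}\,\cdot)-1$. It also follows that, for any $\alpha>b$, the maximum point $x_j$ is unique and nondegenerate for large $j$.

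\smallskip\noindent(C4) \emph{There are $r_1\in[1,R)$ and functions $P$ and $\psi_j>0$ such that, for large $j$, every solution satisfies $\lambda f_j'(u)\le P$, and $(-\Delta-P)\psi_j>0$, in $\overline{\Omega_j}\setminus B_{r_1}$. The functions $\psi_j$ converge to a radial function $\psi$ with $\psi(r)\to0$ as $r\to R$.} In case (b), take $P=1/(8r^2)$ and $\psi_j=r^{-1/2}$. In case (a), take $P=8N$, which is allowed by the argument for \eqref{upper}, and take $\psi_j=(R+1/j-r)^{1/2}$. With $r_1$ close to $R$, we then have $(-\Delta-P)\psi_j\ge1$.

\smallskip
By (C4) and the maximum principle, if $-\Delta\phi\ge W\phi$ in $\Omega_j\setminus B_{r_1}$, with $W\le P$ and $\phi=0$ on $\partial\Omega_j$, then
\begin{equation}\label{barrier}
\phi\ge-C\psi_j\max_{\partial B_{r_1}}|\phi|\qquad\text{in }\Omega_j\setminus B_{r_1}.
\end{equation}

The next proposition replaces uniqueness for the initial value problem.

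\begin{proposition}\label{linear}
Let $\alpha>b$, and let $\mu_j\in\R$ and $\phi_j$ satisfy
\begin{equation}\label{lin}
-\Delta\phi_j=\lambda_jf_j'(u_j)\phi_j+2\mu_j\lambda_jf_j(u_j)\ \text{ in }\Omega_j,\qquad\phi_j=0\ \text{ on }\partial\Omega_j.
\end{equation}
\begin{itemize}
\item[(i)] If $\phi_j(x_j)=0$, then $\mu_j=0$ and $\phi_j=0$ for large $j$.
\item[(ii)] If $N\le9$, $\alpha=\infty$ and $\phi_j(x_j)=1$, then $\mu_j=O(s_j^m)$ and
\[
\phi_j=\Phi_{\alpha_j}+\mu_j\,x\cdot\nabla U_\infty+o(s_j^m)\quad\text{locally uniformly in }B_R\setminus\{0\}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
In (i) put $\iota=0$ and $\gamma=\sigma$. In (ii) put $\iota=1$ and $\gamma=\sigma-m$. The function $J_j=\phi_j-\mu_j(x-x_j)\cdot\nabla u_j$ is a Jacobi field of $u_j$. We write
\[
J_j=\iota\,\Phi_{\alpha_j}\bigl(\sqrt{\lambda_j}\,(x-x_j)\bigr)+\xi_j\cdot\nabla u_j+z_j.
\]
If $\gamma<-1$, we take $\xi_j=0$. If $\gamma>-1$, we choose $\xi_j$ so that $\nabla z_j(x_j)=0$, which is possible because $x_j$ is nondegenerate. In both cases $z_j(x_j)=0$. Let $\mathcal A=\overline{B_{r_1}}$ if $\alpha<\infty$ and $\mathcal A=\overline{B_{r_1}}\setminus B_{1/8}$ if $\alpha=\infty$, and put
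\[
S_j=|\mu_j|+|\xi_j|+\iota s_j^m+\max_{\mathcal A}|z_j|.
\]
If $S_j=0$, then $\mu_j=0$, and $\phi_j=0$ by unique continuation. So assume that $S_j>0$ along a subsequence.

\emph{Step 1: a limit.} Let $\alpha=\infty$. In the variable $y=\sqrt{\lambda_j}(x-x_j)$ we have, in $B_{1/2}$,
\[
\Delta z_j+e^{v_j}z_j=\iota\,(e^{E_{\alpha_j}}-e^{v_j})\Phi_{\alpha_j}.
\]
By (C3), \eqref{mean} and Lemma \ref{radial}(iii), the norm $\|\cdot\|_{\gamma-2}$ of the right-hand side is $o(\iota s_j^m)$. So Lemma \ref{weighted} gives $\|z_j\|_\gamma\le CS_j$.

For any $\alpha>b$, divide $(\mu_j,\phi_j)$ by $\pm S_j$, with the sign that makes the first entry nonnegative. The normalized $\phi_j$ are locally bounded in $\overline{B_{r_1}}$, away from $0$ if $\alpha=\infty$. Outside $B_{r_1}$ they are bounded below by \eqref{barrier}, and hence locally bounded in $B_R$ by Harnack's inequality. So they converge in $C^1_{\rm loc}$ to
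\[
\phi=\mu\,x\cdot\nabla U+Z+\xi\cdot\nabla U+z,\qquad\mu\ge0.
\]
Here $Z$ is a radial Jacobi field of $U$, and $Z=0$ if $\iota s_j^m/S_j\to0$. The function $z$ is also a Jacobi field. If $\alpha=\infty$, then $z=O(r^\gamma)$ near $0$. If $\alpha<\infty$, then $z$ is smooth, $z(0)=0$ and $\nabla z(0)=0$. In both cases $\bar z=0$; for $\alpha=\infty$ this follows from the exponents of \eqref{euler}.

\emph{Step 2: the outer condition.} We claim that
\begin{equation}\label{outer}
\int_{\Sp}|\phi(r\theta)|\,d\theta=o(|U'(r)|)\qquad\text{as }r\to R.
\end{equation}
In case (a), the last term in the normalized equation \eqref{lin} is bounded outside $B_{r_1}$. Since $(-\Delta-P)\psi_j\ge1$, we get $|\phi|\le C\psi$, while $U'(R)\ne0$. In case (b), $h(U)=1$ and $h'(U)=0$ for large $r$. So $|U'|\to\infty$ and $Z$ is bounded at infinity. As $\phi\ge-C\psi$ and $\bar\phi=\mu rU'+Z\le Z$, the integral in \eqref{outer} is bounded. This proves the claim.

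\emph{Step 3: the limit is radial.} Let $a(r)$ be the component of $\phi$ along a spherical harmonic of degree $l\ge1$. The function $p=-U'>0$ solves the equation of degree one. Hence $\mathcal W=r^{N-1}p^2(a/p)'$ satisfies
\[
\mathcal W'=\bigl(l(l+N-2)-(N-1)\bigr)r^{N-3}ap.
\]
Let $l\ge2$ and $a\not\equiv0$. Near $0$, $a$ is asymptotic to a nonzero multiple of $r^l$ if $\alpha<\infty$, and of $r^{\gamma_l}$ if $\alpha=\infty$. So $\mathcal W(0+)=0$, and $|a|/p$ is positive and increasing. This contradicts \eqref{outer}.

Let $l=1$. Green's identity for the smooth Jacobi fields $J_j$ and $\partial_iu_j$ gives
\[
\int_{\partial B_r}\bigl(J_j\,\partial_r\partial_iu_j-\partial_iu_j\,\partial_rJ_j\bigr)=0.
\]
In the limit this says that $\mathcal W=0$. So $a/p$ is constant, and $a=0$ by \eqref{outer}.

We conclude that $\xi\cdot\nabla U+z=0$. The behavior of $z$ at the origin then forces $\xi=0$ and $z=0$. Hence $\mu+\lim\iota s_j^m/S_j=1$. If this limit were $0$, we would have $\phi=x\cdot\nabla U$, which violates \eqref{outer}. This proves (i). In case (ii) it shows that $S_j=O(s_j^m)$, and the expansion follows from $\xi=0$ and $z=0$.
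\end{proof}

\begin{proposition}\label{curve}
For large $j$, problem \eqref{Pj} has exactly one solution $(\lambda(\alpha),u_\alpha)$ with maximum $\alpha$ for each $\alpha>b_j$. It depends continuously on $\alpha$, and smoothly for $\alpha\ge1$.
\end{proposition}

\begin{proof}
We argue by contradiction along sequences, using (C1), (C3) and Proposition \ref{linear}(i). It follows that, for large $j$, every solution has at least one of the following two properties, and has the second one if $\max u\ge1$.
\begin{itemize}
\item It is strictly stable.
\item It has a unique, nondegenerate maximum point $x_0$, and $(\mu,\phi)\mapsto\phi(x_0)$ is injective on the solutions of the linearized problem \eqref{lin}.
\end{itemize}
Fix such a $j$. Let $G$ be the Green operator of $\Omega_j$, which is compact on $C(\overline{\Omega_j})$. The solution set $\mathcal S$ is the zero set of the smooth map $(\lambda,u)\mapsto u-b_j-\lambda Gf_j(u)$, whose derivative is Fredholm of index one.

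Near a strictly stable solution, $\mathcal S$ is a curve parametrized by $\lambda$, and $\partial_\lambda u>0$. Near a solution with the second property, the derivative has a one-dimensional kernel, so it is onto and $\mathcal S$ is again a smooth curve. Along this curve $\max u$ is smooth, with derivative $\phi(x_0)\ne0$. So $\max:\mathcal S\to(b_j,\infty)$ is a local homeomorphism.

This map is proper, because $\lambda f_j(b_j)\,G1\le u-b_j\le\lambda f_j(\max u)\,G1$. It is therefore a covering map. If $\max u$ is close to $b_j$, then $(\lambda,u)$ is close to $(0,b_j)$. By the implicit function theorem at that point, the covering has exactly one sheet.
\end{proof}

By (C2) and (C3), there is $\alpha_0$ such that the following holds for all large $j$ and all $\alpha\ge\alpha_0$. We have $1/2\le\lambda(\alpha)\le2$, and the rescaled solution $v$ satisfies $\|v-E_\alpha\|_\sigma\le1$ in $B_{1/2}$ and $v\le C$ outside this ball. For fixed $j$, the energy $\int|\nabla u_\alpha|^2=\lambda\int(u_\alpha-b_j)f_j(u_\alpha)$ is then bounded. So every sequence $\alpha\to\infty$ has a subsequence along which the convergence in (S2) holds, with a limit that satisfies \eqref{sing}. It remains to show that the limit is unique and to find the type.

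\begin{proposition}\label{typeII}
Let $N\ge10$. For large $j$, all solutions of \eqref{Pj} are strictly stable, {\rm(S2)} holds, and the diagram is of Type II.
\end{proposition}

\begin{proof}
Suppose that the solutions $u_j$ are not strictly stable, and let $\alpha_j\to\alpha$. By (C1), $\alpha>b$. Put $W_j=f_j'(v_j)$, extended by zero. There is $L$ such that
\[
r^2W_j\le m^2+o(1)r^\sigma\ \text{ in }B_L,\qquad r^2W_j\le1\ \text{ outside }B_L.
\]
The first bound follows from Lemma \ref{radial}(ii), (C2) and (C3); near the boundary in case (a) we also use Lemma \ref{planes}(i). The second bound is trivial in case (a) and follows from (C4) in case (b).

Let $\phi$ be a test function and put $\zeta=r^m\phi$. Then
\[
\int(|\nabla\phi|^2-W_j\phi^2)\ge\int_{\Sp}\int_0^\infty\Bigl(r\zeta_r^2+(m^2-r^2W_j)\frac{\zeta^2}r\Bigr)dr\,d\theta.
\]
For $r<r'\le2L$ we have $|\zeta(r\theta)-\zeta(r'\theta)|^2\le\log(r'/r)\int_0^{2L}t\zeta_r(t\theta)^2\,dt$. So on each ray
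\[
\int_0^L\zeta^2r^{\sigma-1}dr\le C_L\Bigl(\int_0^{2L}r\zeta_r^2\,dr+\int_L^{2L}\frac{\zeta^2}r\,dr\Bigr).
\]
As $m^2\ge16$, the quadratic form is at least $c\int\phi^2\min\{r^{\sigma-2},r^{-2}\}$ for large $j$, with $c>0$. This is a contradiction.

Thus all solutions are strictly stable, and $\lambda(\alpha)$ and $u_\alpha$ are strictly increasing in $\alpha$. In particular their limits are unique.
\end{proof}

\begin{proposition}\label{typeI}
Let $3\le N\le9$. For large $j$, {\rm(S2)} holds for \eqref{Pj}, and the diagram is of Type I.
\end{proposition}

\begin{proof}
The pair $\mu=\lambda'(\alpha)/(2\lambda(\alpha))$, $\phi=\partial_\alpha u_\alpha$ solves \eqref{lin}, and $\phi=1$ at the maximum point. Proposition \ref{linear}(ii) applies along every sequence with $j\to\infty$ and $\alpha\to\infty$. So its estimates hold uniformly for large $j$ and $\alpha$. The function $s_\alpha^m$ is integrable in $\alpha$, with $\int_\alpha^\infty s_\beta^m\,d\beta=2s_\alpha^m/m$.

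Hence, for fixed large $j$, $\lambda(\alpha)$ converges to some $\lambda_*$, and $u_\alpha$ converges on a fixed annulus. Any two subsequential singular limits agree on this annulus. By unique continuation they coincide, which proves (S2). Integration over $(\alpha,\infty)$ also gives
\begin{equation}\label{difference}
u_*-u_\alpha=U_\infty-U_\alpha+\frac12\log\frac{\lambda_*}{\lambda(\alpha)}\;x\cdot\nabla U_\infty+o(s_\alpha^m)
\end{equation}
as $j,\alpha\to\infty$, locally uniformly in $B_R\setminus\{0\}$. Here the logarithm is $O(s_\alpha^m)$.

Suppose that, for infinitely many $j$, we have $\lambda(\alpha)\le\lambda_*$ on a half-line. Choose a radial Jacobi field $Z$ of $U_\infty$ with $Z(R)<0$. In case (b), $Z(R)$ means the limit at infinity; it can be prescribed, because there the Jacobi equation is $\Delta Z=0$. By Lemma \ref{radial}(iii), after multiplying $Z$ by a positive constant, we can choose $\alpha_j\to\infty$ in these half-lines so that $s_j^{-m}(U_\infty-U_{\alpha_j})\to Z$.

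Put $\phi_j=s_j^{-m}(u_*-u_{\alpha_j})$. Since $\lambda(\alpha_j)\le\lambda_*$, we have $-\Delta\phi_j\ge W\phi_j$ outside $B_{r_1}$, where $W$ is $\lambda(\alpha_j)$ times a difference quotient of $f_j$. By (C4), $W\le P$. So \eqref{barrier} and \eqref{difference} give $\phi_j\ge-C\psi_j$. On the other hand, $x\cdot\nabla U_\infty<0$, so \eqref{difference} gives $\limsup\phi_j\le Z$. Therefore $Z\ge-C\psi$ on $(r_1,R)$. Letting $r\to R$, we get $Z(R)\ge0$, a contradiction.

The case in which $\lambda(\alpha)\ge\lambda_*$ on a half-line is excluded in the same way, using $-Z$ and $u_{\alpha_j}-u_*$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB} and of Corollary \ref{cor}]
If Theorem \ref{thmA} were false, there would be a $1/j$-round counterexample for every $j$. After translations and dilations these would form a sequence of kind (a). This contradicts Propositions \ref{curve}, \ref{typeII} and \ref{typeI}.

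For Theorem \ref{thmB}, apply these propositions to the sequence (b), fix a large $j$, and put $f(t)=e^{-b_j}f_j(t+b_j)$. This function satisfies \eqref{asf}. Subtracting $b_j$ from the unknown and mapping $\Omega_j$ back to $\Omega$ turns \eqref{Pj} into \eqref{gelfand}, with $\lambda$ multiplied by a positive constant. Properties (S1), (S2) and the type are preserved.

Corollary \ref{cor} follows from the continuity of $\lambda(\alpha)$ and the fact that $\lambda(\alpha)\to0$ as $\alpha\to0$.
\end{proof}

\appendix
\section{An $\e$-regularity result}
\begin{proof}[Proof of Lemma \ref{epsreg}]
Constants depend only on $N$ and $\Lambda$, and we take $\e_1\le1$. Let $S_\rho v(x)$ be the mean of $v$ over $\partial B_\rho(x)$. Since $v$ is superharmonic, $S_\rho v(x)\le C\e_1\rho^{-N/2}$. For $x\in B_{3/4}$ put
\[
\ell(x)=\inf\{s\ge3:\ S_{e^{-s}}v(x)\ge s/4\}\in[3,\infty].
\]
Then $\ell\ge\ell_0$, where $\ell_0\to\infty$ as $\e_1\to0$. We claim that $\ell=\infty$ in $B_{1/2}$ if $\e_1$ is small.

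\emph{Step 1: choice of a point.} Suppose that $\ell(x)<\infty$ for some $x\in B_{1/2}$. If some $y$ with $|y-x|\le\ell(x)^{-1/(2N)}$ has $\ell(y)<\ell(x)/2$, replace $x$ by $y$, and repeat. The process stops, and the total displacement is at most $C\ell_0^{-1/(2N)}$. We obtain $x\in B_{5/8}$ such that, with $\ell=\ell(x)<\infty$ and $d=\ell^{-1/(2N)}$,
\[
\ell(y)\ge\ell/2\qquad\text{for }y\in B_d(x).
\]
In Steps 2 and 3 all balls are centered at $x$, and $e^{-\ell}\le r\le d$. We put
\[
D(r)=r^{2-N}\int_{B_r}|\nabla v|^2,\qquad M(r)=r^{2-N}\int_{B_r}H(y,v)\,dy.
\]

\emph{Step 2: the mass is much smaller than the energy.} Let $c=S_{2r}v(x)$. Then $c\le\frac14\log(1/r)\le\ell/4$. Test the equation with $(v-c)_+$ times a cutoff function, and use Poincar\'e's inequality. This gives
\begin{equation}\label{cacc}
r^{2-N}\int_{B_r}(v-c)_+H+r^{-N}\int_{B_r}(v-c)^2\le CD(2r).
\end{equation}
We split $M(r)$ according to the value of $v$. The set $\{v\le\log(1/r)\}$ contributes at most $Cr$. By \eqref{cacc}, the set $\{v\ge\ell/2\}$ contributes at most $CD(2r)/\ell$.

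For the remaining values, let $k\in\log(1/r)+\{0,1,2,\dots\}$ with $k\le\ell/2$. By Step 1, $S_{e^{-k}}v\le k/4$ in $B_r$. Hence
\[
|\{v\ge k\}\cap B_r|\le\int_{B_r}|v-S_{e^{-k}}v|^2\le e^{-2k}\int_{B_{2r}}|\nabla v|^2.
\]
On $\{k\le v<k+1\}$ we have $H\le\Lambda e^{k+1}$. So these sets together contribute at most $CrD(2r)$.

Put $Q(r)=r^{2-N}\int_{B_r}(\cH+r|\nabla_x\cH|)$. By \eqref{structure} and \eqref{cacc}, and since $rc\le1$, we have $Q(r)\le C(r+M(r)+rD(2r))$. Altogether,
\begin{equation}\label{mass}
M(r)+Q(r)\le Cr+C(r+\ell^{-1})D(2r).
\end{equation}

\emph{Step 3: almost monotonicity.} The Pohozaev identity gives
\[
\frac{d}{dr}\Bigl(\frac{D(r)}2-r^{2-N}\int_{B_r}\cH\Bigr)
=r^{2-N}\int_{\partial B_r}v_r^2-r^{1-N}\int_{B_r}\bigl(2\cH+(y-x)\cdot\nabla_x\cH\bigr).
\]
The right-hand side is at least $-2Q(r)/r$. So $D(r)\le D(d)+2Q(r)+4\int_r^dQ(s)\,ds/s$. For $d\le s\le2d$ we have $D(s)\le d^{2-N}\le\ell^{1/2}$. By \eqref{mass}, the function $D^*(r)=\sup_{r\le s\le2d}D(s)$ satisfies
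\[
D^*(r)\le C\ell^{1/2}+C(d+\ell^{-1})D^*(r)+C\int_r^d\Bigl(1+\frac1{\ell s}\Bigr)D^*(s)\,ds.
\]
The second term can be absorbed if $\ell_0$ is large. Moreover, $\int_{e^{-\ell}}^d(1+(\ell s)^{-1})\,ds\le2$. Gronwall's inequality therefore gives $D^*\le C\ell^{1/2}$ on $[e^{-\ell},d]$. Using \eqref{mass} once more, we obtain
\[
\frac\ell4=S_{e^{-\ell}}v(x)=S_dv(x)+\frac1{|\Sp|}\int_{e^{-\ell}}^d\frac{M(r)}r\,dr\le C\ell^{1/2}.
\]
This is impossible for large $\ell_0$, and the claim is proved.

\emph{Step 4: conclusion.} Let $x$ maximize $(\frac12-|x|)e^{v(x)/2}$ over $\overline{B_{1/2}}$, and suppose that the maximum is large. Then $v(x)$ is large, and $\rho=e^{-v(x)/2}$ is at most $(\frac12-|x|)/2$. Hence $e^v\le4\rho^{-2}$ in $B_\rho(x)$. By the equation and the claim,
\[
v(x)\le S_\rho v(x)+C\le v(x)/8+C,
\]
a contradiction. So the maximum is bounded by a constant, and $v\le C$ in $B_{1/4}$.
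\end{proof}

\end{document}
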